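\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}\newcommand{\W}{\mathcal W}\newcommand{\A}{\mathcal A}
\newcommand{\sB}{\mathsf B}\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title[A broken line rule in every Lie type]{A broken line rule for fixed loci of loops in flag varieties of every Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex simple group. A general polynomial loop with a prescribed pole fixes a subvariety of the flag variety, whose pieces are indexed by Mirkovi\'c--Vilonen cycles of weight zero. We give a manifestly positive formula for the Schubert expansion of any product of their classes. The formula counts broken lines in a cluster scattering diagram. For simply laced $G$ it places the coefficients in $\#\mathrm P$. In type $A$ the classes include those of all components of all Springer fibres. The proof uses a tropical correspondence theorem for the Bethe equations of an arbitrary skew-symmetrizable matrix.
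\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry describes the quantum cohomology of a flag variety by a superpotential on an open Richardson variety \cite{Rie}. Li, Rietsch, Yang and Zhang \cite{LRYZ} wrote this superpotential in Pl\"ucker coordinates in type $A$, and used it to discover identities among Schubert classes. They point to manifestly positive formulas as a central goal of Schubert calculus, and they ask for closer ties between that subject and mirror symmetry in all Lie types.

For the classical structure constants of type $A$, positive rules have just appeared \cite{Nonneg,Lam,Weight}. We know of no comparable rule in the other types, or for all quantum structure constants, and we do not obtain one here. We prove a positive rule, uniform in the Lie type, for all products of a large family of classes in ordinary cohomology. Its terms are the broken lines of log Calabi--Yau mirror symmetry.

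Let $G$ be simple and simply connected, and put $\OO=\C[[z]]$. For a dominant element $\lambda\neq0$ of the coroot lattice, consider the variety of loops
\[
\W^\lambda=\{h\in G[z^{-1}] \mid h(\infty)=1,\ h\in G(\OO)z^{-\lambda}G(\OO)\}.
\]
The irreducible components $Z$ of $\W^\lambda\cap U_+[z^{-1}]$ are the Mirkovi\'c--Vilonen (MV) cycles of weight zero. The set of flags fixed by $h(z)$ for every $z$ is the union of the varieties
\[
\mathcal B_h^Z=\{gB_+\in G/B_+\mid g^{-1}hg\in Z\}.
\]
For general $h\in\W^\lambda$, the variety $\mathcal B^Z_h$ is empty or of pure codimension $\langle\lambda,\rho\rangle$. We denote its class by $\kappa_Z$. Given such cycles $Z_j\subset\W^{\lambda_j}$, write
\[
\kappa_{Z_1}\cdots\kappa_{Z_m}=\sum_{\ell(w)=D}c^w\sigma_w,\qquad D=\sum_j\langle\lambda_j,\rho\rangle .
\]
For an extremal weight vector $v_\gamma$ of a fundamental representation, let $e_Z(\gamma)$ be the order of the pole of $Xv_\gamma$ at $z=0$, for general $X\in Z$. These integers are the support numbers of the MV polytope of $Z$.

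\begin{thm}\label{main}
The coefficient $c^w$ vanishes unless
\begin{equation}\label{star}
e_{Z_j}(w^{-1}\omega_i)=\langle\lambda_j,\omega_i\rangle\quad\text{for all } i,j.
\end{equation}
If \eqref{star} holds, then
\begin{equation}\label{formula}
c^w=\sum_{(e_\alpha)}|\det M|\prod_{\alpha\in\A}N_Q(g_\alpha,e_\alpha),\qquad Q=M^{-1}\eta .
\end{equation}
\end{thm}

The finite set $\A$ and the integer vectors $g_\alpha$ and $e$ are read off from a reduced word of $w$ in Section \ref{s:data}. The sum is over the decompositions $e=\sum e_\alpha$ into nonnegative vectors for which the matrix $M$ of \eqref{M} is invertible, and $\eta$ is any generic real vector. The number $N_Q(g,e)$ counts broken lines ending at $Q$. It is given by the subtraction-free rules (R1)--(R3) of Section \ref{s:rule}.

\begin{thm}\label{sharpP}
For simply laced $G$ the coefficients $c^w$ form a function in $\#\mathrm P$. That is, they count objects of polynomial size that can be recognized in polynomial time. The input is the Cartan matrix, a reduced word of $w$, and the Lusztig data of the $Z_j$ for a reduced word of $w_0$ beginning with the reverse of that word.
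\end{thm}

\begin{remark}
Let $G=SL_n$ and let $x$ be nilpotent of Jordan type $\mu$. The map $x\mapsto1+x/z$ identifies the orbit of $x$ with a dense subset of $\W^\lambda$, where $\lambda=(1-\mu_n,\dots,1-\mu_1)$ \cite{Lus}. The $\mathcal B^Z_h$ are then the components of the Springer fibre of $x$. So the case $m=1$ answers Springer's question of expanding these components in the Schubert basis. Earlier answers cover hook shapes \cite{Gue}, certain homogeneous components \cite{GZ}, and components that are Richardson varieties \cite{KP,ST}. In any type, $x\mapsto\exp(x/z)$ treats the nilpotent elements with $(\operatorname{ad}x)^3=0$ in the same way. For other $\lambda$ the loops need not come from a nilpotent orbit.
\end{remark}

\begin{example}
Let $G=Sp_4$ with $\alpha_1$ short, and let $\lambda=\alpha_1^\vee+2\alpha_2^\vee$. The fixed locus is the subregular Springer fibre, a chain of three lines. Take the cycle $Z$ that gives the two outer lines, and $w=s_1s_2s_1$. Here $e=\eps_1$, and $M$ is invertible only if this vector is assigned to one of the two points $\beta,\beta'$ attached to $\alpha_2$. Then $|\det M|=2$ and $Q_1=\pm(\eta_\beta-\eta_{\beta'})/2$. The product in \eqref{formula} is $1$ if $Q_1<0$ and is $0$ otherwise. Hence $c^w=2$, as it should be.
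\end{example}

The proof turns each fixed flag into a rational curve in a cluster variety, described by Bethe equations. The loop prescribes the values of certain functions at marked points of the curve. These values are tame symbols. A form of Weil reciprocity then shows that, if they are tropically generic, the curve passes through a tropically generic point $Q$. The count therefore splits into local contributions. This gives Theorem \ref{tropical}, which holds for every skew-symmetrizable matrix.

\begin{remark}
Several ingredients have known sources. The coordinates of Lemma \ref{coords} are the usual ones on monopole spaces and slices \cite{FKMM,KWWY}, and our exchange matrix is that of \cite{BFZ}. Scattering diagrams and broken lines come from \cite{KS,GPS,GHKK}. Keel and Yu \cite{KY} showed that theta functions count non-archimedean discs, and that constant terms of their products count rational curves through one general point. Lemmas \ref{finite}, \ref{glue} and \ref{wall} are elementary counterparts of parts of their work. Our curves satisfy conditions at many marked points instead, and this is the new feature of Theorem \ref{tropical}. The rank two combinatorics is due to Burcroff, Lee and Mou \cite{BLM}.
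\end{remark}

\subsection*{Remarks for further directions}
An arbitrary Schubert condition imposes constraints that are not tame symbols, so Lemma \ref{recip} does not apply to it. A positive treatment of such constraints is what this method would need in order to reach all structure constants. In the types that are not simply laced, $M$ can have fractional entries. This is the only reason for the restriction in Theorem \ref{sharpP}.

\medskip
Section 2 fixes notation and states the results that we quote. In Section 3 we identify $c^w$ with a number of solutions of Bethe equations. In Section 4 we count these solutions and prove both theorems, assuming Lemma \ref{positive}. Section 5 proves that lemma and gives the combinatorial rule.

\section{Preliminaries}

\subsection{Notation}
Let $B_\pm=TU_\pm$ be opposite Borel subgroups of $G$. Let $r$ be the rank, and put $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. We write $x_i^\pm(t)$ for the simple root subgroups and $\dot s_i$ for the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put
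\[
u_i(t)=x_i^-(1/t)\,\alpha_i^\vee(t)=x_i^+(t)\,\dot s_i\,x_i^+(1/t).
\]
The principal minors are defined by $\Delta_i(n_-\tau n_+)=\omega_i(\tau)$. A loop $n$ in $U_-$ is regular at a point if and only if all $nv_{\omega_i}$ are regular there. The same holds for $U_+$ and the dual covectors $v^*_{\omega_i}n$. The class $\sigma_w$ is dual to the closure of $C_w=B_+wB_+/B_+$.

Fix a reduced word $(i_1,\dots,i_D)$ of $w$. Each $g\in U_+\dot wU_+$ determines unique cosets $g_kU_+$ with $g_0=1$, $g_D=g$ and $g_{k-1}^{-1}g_k\in U_+\dot s_{i_k}U_+$. If $g=n\dot w$ with $n\in U_+$, then $g_k=n\dot s_{i_1}\cdots\dot s_{i_k}$, and so
\begin{equation}\label{chamber}
g_kv_{\omega_i}=\pm\, g\,v_{s_{i_D}\cdots s_{i_{k+1}}\omega_i}.
\end{equation}
If all $\Delta_{i_k}(g_k)$ are nonzero, induction on $k$ gives
\begin{equation}\label{factor}
g_kU_+=u_{i_1}(t_1)\cdots u_{i_k}(t_k)U_+,\qquad t_k=\Delta_{i_k}(g_k)/\Delta_{i_k}(g_{k-1}).
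\end{equation}

\subsection{MV cycles}\label{s:MV}
We view $\W^\lambda$ inside $G(\OO)\backslash G((z))$. It is irreducible of dimension $2\langle\lambda,\rho\rangle$. Its elements have a pole of order $\langle\lambda,\omega_i\rangle$ in the $i$-th fundamental representation. Each $Z$ has dimension $\langle\lambda,\rho\rangle$ and is stable under right multiplication by $B_+(\OO)$ \cite{MV}.

\begin{thm}[Kamnitzer \cite{Kam}]\label{kam}
Let $(j_1,j_2,\dots)$ be a reduced word of $w_0$, and put $w_l=s_{j_1}\cdots s_{j_l}$ for $l\geq0$. The numbers $e_Z(w_l\omega_i)$ determine $Z$. If $X\in G((z))$ and each $Xv_{w_l\omega_i}$ has pole order $e_Z(w_l\omega_i)$, then $X$ lies in the closure of $Z$. For $j=j_l$ the integers
\begin{equation}\label{edge}
e_Z(w_{l-1}\omega_j)+e_Z(w_l\omega_j)+\sum_{i\ne j}a_{ij}\,e_Z(w_l\omega_i)
\end{equation}
are nonnegative. They form the Lusztig datum of $Z$.
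\end{thm}

We always take a word beginning with $(i_D,\dots,i_1)$. Suppose that $Z$ satisfies \eqref{star}. For $l\ge D$, the vector $v_{w^{-1}\omega_i}$ lies in the span of $B_+v_{w_l\omega_i}$. Since $Z$ is $B_+$-stable,
\begin{equation}\label{tail}
e_Z(w_l\omega_i)=\langle\lambda,\omega_i\rangle\qquad(l\ge D).
\end{equation}

\subsection{Tight gradings}
Let $T_{(a,b),f}$ be the ring automorphism $\mathsf x\mapsto f^{-b}\mathsf x$, $\mathsf y\mapsto f^a\mathsf y$. Take series $F_1=\sum p_{1,k}\mathsf x^k$ and $F_2=\sum p_{2,k}\mathsf y^k$ with constant term $1$. There is a unique factorization \cite{KS}
\begin{equation}\label{vertex}
T_{(1,0),F_1}T_{(0,1),F_2}=\prod_{b/a\text{ decreasing}}T_{(a,b),f_{(a,b)}}
\end{equation}
over coprime pairs $(a,b)\in\N^2$, where $f_{(a,b)}$ is a series in $\mathsf x^a\mathsf y^b$ with constant term $1$. One has $f_{(1,0)}=F_1$ and $f_{(0,1)}=F_2$.

\begin{thm}[Burcroff--Lee--Mou \cite{BLM}]\label{blm}
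Let $(\beta_1,\beta_2)=k(a,b)$ with $a,b,k>0$. Choose $m_i\ge\beta_i$ with $\beta_1m_2-\beta_2m_1=k$. The coefficient of $\mathsf x^{\beta_1}\mathsf y^{\beta_2}$ in $f_{(a,b)}$ is
\[
\sum_\omega\ \prod_{u\text{ horizontal}}p_{2,\omega(u)}\prod_{v\text{ vertical}}p_{1,\omega(v)} .
\]
Here $\omega$ runs over the tight gradings of the maximal Dyck path in the $m_1\times m_2$ rectangle with vertical total $\beta_1$ and horizontal total $\beta_2$.
\end{thm}

A grading assigns a nonnegative integer to each edge of the path. Tightness \cite[Section 2]{BLM} is a list of conditions comparing sums of $\omega$ along subpaths with numbers of edges. We use only that it can be checked in polynomial time, and that $m_1,m_2$ can be taken of size $O(\beta_1+\beta_2)$.

\section{The Bethe equations}

\subsection{The general system}
Let $I$ be a finite set and $\sB=(b_{kl})$ an integer $I\times I$ matrix. Assume that $(\delta_kb_{kl})$ is skew-symmetric for some positive integers $\delta_k$. Put $\langle e,Q\rangle=\sum\delta_ke_kQ_k$, and let $\eps_k$ be the unit vectors. Fix $e\in\N^I$ and distinct \emph{marked points} $z_\alpha\in\C$ with vectors $g_\alpha\in\Z^I$, for $\alpha$ in a finite set $\A$.

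\begin{defn}
A \emph{solution} consists of nonzero scalars $c_k$ and monic polynomials $p_k$ of degree $e_k$, for $k\in I$, with the following properties. The polynomial $\prod p_k\prod(z-z_\alpha)$ is squarefree, and
\[
Y_k(z)=c_k\prod_\alpha(z-z_\alpha)^{g_{\alpha,k}}\prod_lp_l(z)^{b_{kl}}
\]
equals $-1$ at every root of $p_k$. The data are \emph{balanced} if $\sum g_\alpha+\sB e=0$.
\end{defn}

\subsection{The system of a reduced word}\label{s:data}
Let $J=\{-r,\dots,-1\}\cup\{1,\dots,D\}$. Put $i_{-i}=i$ and $g_{-i}=1$, and set
\[
\gamma_k=s_{i_D}\cdots s_{i_{k+1}}\omega_{i_k}\quad(k>0),\qquad\gamma_{-i}=w^{-1}\omega_i .
\]
Let $k^+$ and $k^-$ be the next and the previous index with the same letter as $k$. Let $k(j)$ be the last index $\le k$ with letter $j$.

Assume \eqref{star}. Since $e_Z(\omega_i)=0<\langle\lambda,\omega_i\rangle$, every letter occurs in the word. Hence $I=\{k\in J\mid k^+\text{ exists}\}$ contains the negative indices and has $D$ elements. For $k\in I$ define a monomial in variables $P_l$, $l\in J$, by
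\begin{equation}\label{Y}
Y_k=\frac{P_{k^+}}{P_{k^-}}\prod_{j\ne i_k}\Big(\frac{P_{k^+(j)}}{P_{k(j)}}\Big)^{a_{j\,i_k}} .
\end{equation}
Factors whose index does not exist are omitted. Let $b_{kl}$, for $k,l\in I$, be the exponent of $P_l$ in $Y_k$. If $i_k\neq i_l$, then $b_{kl}$ equals $a_{i_li_k}$ when $k<l<k^+<l^+$, equals $-a_{i_li_k}$ when $l<k<l^+<k^+$, and is zero otherwise. So we may take $\delta_k$ inversely proportional to $|\alpha_{i_k}|^2$.

Put $e^{(j)}=(e_{Z_j}(\gamma_k))_{k\in I}$ and $d_i=\sum_j\langle\lambda_j,\omega_i\rangle$. Let $e$ be $\sum_je^{(j)}$ with the entries of negative index replaced by $0$. The set $\A=\A_0\sqcup\A_1$ has two parts.
\begin{enumerate}
\item $\A_0$ indexes $m$ fixed points $\xi_1,\dots,\xi_m$. The point $\xi_j$ carries the vector $-\sB e^{(j)}$.
\item $\A_1$ has, for each $i$, exactly $d_i$ elements $\alpha$ with $f(\alpha):=-i$. They carry $g_\alpha=\sB\eps_{f(\alpha)}$.
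\end{enumerate}
These data are balanced, and $|\A_1|=D=|I|$.

We can encode $(c,p)$ by rational functions $P_k$, $k\in J$, that are finite and nonzero at $\infty$, with $P_{-i}(\infty)=1$. The only poles of $P_k$ are at the $\xi_j$, of orders $e_{Z_j}(\gamma_k)$. Its zeros are the roots of $p_k$ if $0<k\in I$, and the $z_\alpha$ with $f(\alpha)=k$ if $k<0$. It is constant if $k\notin I$. The two definitions of $Y_k$ then agree. Indeed, \eqref{Y} is unitriangular, so the $c_k$ correspond bijectively to the values $P_1(\infty),\dots,P_D(\infty)$.

\subsection{Coordinates on loops}
Let $\W=\prod_j\W^{\lambda_j}$. We identify $(h_j)\in\W$ with the loop
\[
h(z)=h_1(z-\xi_1)\cdots h_m(z-\xi_m).
\]
The factors are unique, since a loop that is regular on $\mathbb P^1$ is constant. The variety
\[
\mathcal I=\{(gB_+,h)\in C_w\times\W\mid g^{-1}h_jg\in Z_j\text{ for all }j\}
\]
is irreducible of dimension $2D=\dim\W$. By Kleiman's theorem, $c^w$ is the degree of $\mathcal I\to\W$. We take $g\in U_+\dot w$, and put $P_k=\Delta_{i_k}(hg_k)$.

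\begin{lemma}\label{general}
At a general point of $\mathcal I$, the function $P_k$ has pole order $e_{Z_j}(\gamma_k)$ at $\xi_j$ and is nonzero at $\infty$. The zeros of all the $P_k$ are simple and pairwise distinct. At a general point of $\W$ the same holds for the $P_{-i}$, with pole orders $\langle\lambda_j,\omega_i\rangle$.
\end{lemma}

\begin{proof}
Replacing $(g,h)$ by $(ng,nhn^{-1})$, with $n\in U_+$, replaces $P_k$ by $\Delta_{i_k}(nhg_k)$. Recall that $B_-U_+$ is dense in $G$. So for general $n$ this function has the same order as the vector $hg_kv_{\omega_{i_k}}$ at each $\xi_j$ and at $\infty$. Its zeros are simple by Kleiman's theorem. For fixed $z$, the conditions $P_k(z)=0$ define distinct prime divisors in $B_-\backslash G$. Hence no two $P_k$ have a common zero for general $n$.

By \eqref{chamber}, the vector above has the order of $g^{-1}hg\,v_{\gamma_k}$. Near $\xi_j$ the loop $g^{-1}hg$ is a general element of $Z_j$, multiplied on both sides by regular loops in $U_+$. This gives the pole order $e_{Z_j}(\gamma_k)$. For the last claim, conjugate $h$ by a general element of $G$.
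\end{proof}

In particular $c^w=0$ unless \eqref{star} holds. We assume \eqref{star} for the rest of this section. For general $h\in\W$ write $h=n_-\tau n_+$, and let $z_\alpha$, for $f(\alpha)=-i$, be the zeros of $P_{-i}=\omega_i(\tau)$.

\begin{lemma}\label{coords}
The loop $n_+$ is regular away from the $z_\alpha$, $\alpha\in\A_1$. If $f(\alpha)=-i$, there is an $r_\alpha\in\C^*$ such that $x_i^+(-r_\alpha/(z-z_\alpha))\,n_+$ is regular at $z_\alpha$. The map $h\mapsto(z_\alpha,r_\alpha)$ is birational, where points with the same $f(\alpha)$ are unordered.
\end{lemma}

\begin{proof}
At $\xi_j$ the minor $\Delta_i(h)$ has the largest pole of any matrix entry in its representation. So both $n_\pm$ are regular there. At $z_\alpha$ only $\Delta_i(h)$ vanishes, so $h$ lies in the big cell for the $i$-th minimal parabolic subgroup. The form of the pole now follows from the case of $SL_2$.

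Suppose that $h$ and $h'$ have the same image. Then $\tau=\tau'$. The loop $n_+^{-1}n_+'$ is regular everywhere, so it equals $1$. Thus $h'h^{-1}=n_-'n_-^{-1}$. This loop is also regular everywhere, and so $h=h'$. Both varieties have dimension $2D$.
\end{proof}

\subsection{Fixed flags as solutions}
Given nonzero rational functions $P_k$, $k\in J$, put $t_k=P_k/P_{k^-}$ and $\hat g=u_{i_1}(t_1)\cdots u_{i_D}(t_D)$.

\begin{lemma}\label{local}
Suppose that one $P_k$, with $k\in I$, has a simple zero at $\zeta$, and that all other $P_l$ are units there.
\begin{enumerate}
\item If $k>0$, then $\hat g$ is regular at $\zeta$ if and only if $Y_k(\zeta)=-1$.
\item If $k=-i$, then $x_i^+(-\psi_i)\hat g$ is regular at $\zeta$, where $\psi_i=Y_{-i}P_{-i}^{-1}\prod_{j<i}P_{-j}^{-a_{ji}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i=i_k$. Write the product of the factors strictly between positions $k$ and $k^+$ as $n'\tau'$. Here $\tau'$ is a loop in $T$, and $n'$ is a product of factors $x_j^-$ with $j\ne i$. Both are regular at $\zeta$.

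In case (1) put $t=t_k$ and $n''=\alpha_i^\vee(t)n'\alpha_i^\vee(t)^{-1}$. Since $Y_k=\alpha_i(\tau')\,t\,t_{k^+}$, we have
\[
u_i(t)\,n'\tau'\,u_i(t_{k^+})=\big[x_i^-(1/t)\,n''\,x_i^-(-1/t)\big]\;x_i^-\Big(\frac{1+Y_k^{-1}}t\Big)\;\tau'\alpha_i^\vee(t\,t_{k^+}).
\]
Each factor $x_j^-$ of $n''$ has argument divisible by $t^{-a_{ij}}$. So the bracket is regular by the Serre relations, and (1) follows.

In case (2), the subgroup $x_i^+$ commutes with $n'$. Hence
\[
n'\tau'u_i(t_{k^+})=x_i^+\big(\alpha_i(\tau')t_{k^+}\big)\;n'\tau'\dot s_i\,x_i^+(1/t_{k^+}),
\]
and $\alpha_i(\tau')t_{k^+}=\psi_i$.
\end{proof}

\begin{prop}\label{bethe}
For general $(z_\alpha,y_\alpha)_{\alpha\in\A_1}$, the coefficient $c^w$ is the number of solutions with $Y_{f(\alpha)}(z_\alpha)=y_\alpha$ for all $\alpha\in\A_1$.
\end{prop}

\begin{proof}
Fix a general $h$. For $f(\alpha)=-i$, the residue of $\psi_i$ at $z_\alpha$ is $Y_{-i}(z_\alpha)$ times a nonzero function of the marked points. By Lemma \ref{coords} it suffices to match the fibre of $\mathcal I$ over $h$ with the solutions for which these residues equal $r_\alpha$.

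Let $gB_+$ lie in the fibre. Its functions $P_k$ have the required form by Lemma \ref{general}. Since $\Delta_{i_k}(n_+g_k)=P_k/P_{-i_k}$, formula \eqref{factor} gives $\hat gU_+=n_+gU_+$. At a zero of $P_k$ with $k>0$, the loop $n_+g$ is regular and lies in $B_-U_+$. So $\hat g$ is regular there, and $Y_k=-1$.

At $z_\alpha$ put $\varkappa=x_i^+(-\psi_i)\hat g$, and write $\Delta_i(x_i^+(s)\varkappa)=\Delta_i(\varkappa)+s\Delta'$. The function $\Delta'$ is a unit, because $\Delta_i(\hat g)$ has a pole. By Lemma \ref{coords} the expression is regular for $s=\psi_i-r_\alpha/(z-z_\alpha)$. So the residue of $\psi_i$ is $r_\alpha$. We have obtained a solution, and it determines $gB_+=\hat g(\infty)B_+$.

Conversely, take a solution with these residues. By Lemma \ref{local}, the loop $n_+^{-1}\hat g$ is regular away from the $\xi_j$. Consider one $\xi_j$. We take it to be $0$ and drop the index $j$.

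Prepend to $\hat g$ the constant factors $u_i(1)$ that complete $(i_1,\dots,i_D)$ to the reverse of the word in Section \ref{s:MV}. Call the result $\hat g'$, and let $\hat g'_l$ be the product with the last $l$ factors removed. By \eqref{tail}, the minor $\Delta_i(z^{-\lambda}\hat g'_l)$ has pole order $e_Z(w_l\omega_i)$ for all $l$ and $i$. Moving the torus factors to the right writes $z^{-\lambda}\hat g'_l$ as a product of factors $x^-$, followed by an element of $T$. The orders of vanishing of the arguments are the numbers \eqref{edge}. Hence
\begin{equation}\label{integral}
z^{-\lambda}\hat g'_l\in U_-(\OO)\,T((z)),\qquad\text{and likewise}\qquad z^{-\lambda}\hat g\in U_-(\OO)\,T(\OO).
\end{equation}
Write $\hat g'\in n'\dot w_0U_+$ with $n'\in U_+((z))$. By \eqref{chamber} and \eqref{integral}, the loop $X=z^{-\lambda}n'\dot w_0$ satisfies the hypothesis of Theorem \ref{kam}. So its poles in the $i$-th fundamental representation have order at most $\langle\lambda,\omega_i\rangle$. Applying $v^*_{\omega_i}$ shows that $n'$ is regular. Therefore all $\hat g'v_{\omega_i}$ and all $\hat gv_{\omega_i}$ are regular at $0$.

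The vectors $n_+^{-1}\hat gv_{\omega_i}$ are thus regular on $\mathbb P^1$, and hence constant. So $\hat gU_+=n_+gU_+$ for a constant $g\in U_+\dot w$, and \eqref{factor} gives $P_k=\Delta_{i_k}(hg_k)$. By \eqref{integral}, the vectors $hgv_{\omega_i}=n_-\tau\hat gv_{\omega_i}$ are also regular everywhere. Hence $g^{-1}hg$ is a loop in $U_+$. It factors inside the nilpotent group $U_+$ according to its poles. By uniqueness of the factors, each $g^{-1}h_jg$ lies in some MV cycle $Z_j'\subset\W^{\lambda_j}$.

Since $h$ is general, Lemma \ref{general} applies to the tuple $(Z'_j)$. It gives $e_{Z_j'}(\gamma_k)=e_{Z_j}(\gamma_k)$ for all $k\in J$. By \eqref{tail} and Theorem \ref{kam}, we conclude that $Z_j'=Z_j$.
\end{proof}

\section{The tropical formula}

In this section and the next, $\sB$ is any skew-symmetrizable matrix. We call a real vector \emph{generic} if its entries are linearly independent over $\Q$.

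\subsection{Finiteness and reciprocity}

\begin{lemma}\label{finite}
For general $c$ there are finitely many solutions.
\end{lemma}

\begin{proof}
Take a component of the variety of solutions that dominates the torus of $c$. Let $L$ be its function field, with the roots adjoined. For a derivation $\partial$ of $L/\C$ put $s(\partial)=(\partial\log Y_k)_k\in L(z)^I$. Its poles are simple and lie at the roots. At a root $\zeta$ of $p_l$, its residue is $-(\partial\zeta)\sB\eps_l$, whose $l$-th entry is zero. If $\partial\zeta=0$, then the $l$-th entry of $s(\partial)$ vanishes at $\zeta$, because $Y_l(\zeta)=-1$.

Consider the determinant of $|I|$ such vectors. After a linear change we may assume that all derivations but one kill $\zeta$. The residue at $\zeta$ is then a determinant with zero $l$-th row. So the determinant does not depend on $z$, and it equals its value $\det(\partial_a\log c_k)$ at $\infty$. This value is nonzero for suitable $\partial_a$.

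If $\partial c=0$, Cramer's rule now gives $s(\partial)=0$. Each root is a zero of some nonzero function $Y_l+1$, so $\partial$ kills it. Thus $L$ is algebraic over $\C(c)$.
\end{proof}

Now take a solution over an algebraically closed field with a real valuation $\val$ that is trivial on $\C$. Let $\val_{a,s}$ be the Gauss valuation with $\val_{a,s}(z-b)=\min(s,\val(a-b))$. For a set $\DD$, let $e_\DD\in\N^I$ count the roots of the $p_k$ that lie in $\DD$.

\begin{lemma}\label{recip}
Let $\DD=\{z\mid\val(z-a)>s\}$.
\begin{enumerate}
\item If $\DD$ contains no marked point, then $\langle e_\DD,\val_{a,s}Y\rangle=0$.
\item If its only marked point is $z_\alpha$, and $g_\alpha=\sB\eps_f$, then
\[
\langle e_\DD+\eps_f,\val_{a,s}Y\rangle=\delta_f\val Y_f(z_\alpha).
\]
\item Let the data be balanced, and suppose that $\val c$ or $\val_{0,0}Y$ is generic. Then these two vectors are equal, and every root lies in one of the discs $\DD_\alpha=\{\val(z-z_\alpha)>0\}$.
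\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), a root $\zeta\in\DD$ of $p_k$ satisfies
\[
0=\val Y_k(\zeta)=\val_{a,s}Y_k+\sum_{\zeta'}b_{k\,l(\zeta')}\big(\val(\zeta-\zeta')-s\big).
\]
Here $\zeta'$ runs over the other roots in $\DD$, and $\zeta'$ is a root of $p_{l(\zeta')}$. Multiply by $\delta_k$ and sum over $\zeta$. The double sum vanishes by skew-symmetry. For (2), treat $z_\alpha$ as one more root of $p_f$.

For (3), note that $Y$ is a unit at $\infty$. So the same computation in the coordinate $1/z$ gives $\langle e_\DD,\val_{0,0}Y\rangle=0$ for $\DD=\{\val z<0\}$. If $\val_{0,0}Y$ is generic, this equation and (1) exclude all roots outside the $\DD_\alpha$. Then $\val_{0,0}Y=\val c$.

Suppose instead that $\val c$ is generic, and that some root $a$ has minimal valuation $s<0$. Then $\val_{a,s}Y=\val c$, which contradicts (1). So again $\val_{0,0}Y=\val c$.
\end{proof}

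\subsection{Local counts and gluing}
Let $Q\in\R^I$ be generic. For a $\C$-algebra $R$, let $R_Q$ be the ring of series $\sum_{\gamma\in\Q^I}a_\gamma c^\gamma$ with $a_\gamma\in R$ and $\gamma\cdot Q\to+\infty$. The Novikov field $\C_Q$ is complete and algebraically closed, and $\val c=Q$.

\begin{defn}
Let $N_Q(g,e)$ be the number of solutions over $\C_Q$ with this $c$, with one marked point $0$ carrying the vector $g$, and with all roots of positive valuation.
\end{defn}

\begin{lemma}\label{glue}
The number of solutions over $\C_Q$ with this $c$, with $e_\alpha$ roots in $\DD_\alpha$ for each $\alpha$ and with no other roots, is $\prod_\alpha N_Q(g_\alpha,e_\alpha)$.
\end{lemma}

\begin{proof}
A \emph{$1$-unit} of $R_Q$ is $1$ plus terms of positive valuation. A tuple $u=(u_k)$ of $1$-units defines an $R$-algebra automorphism $\Phi_u:c^\gamma\mapsto c^\gamma u^\gamma$ of $R_Q$. These automorphisms form a group $\mathcal G(R)$.

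Put $\varpi_\alpha=z-z_\alpha$, $R_\alpha=\C((\varpi_\alpha))$ and $R_\alpha^+=\C[[\varpi_\alpha]]$. Let $R^-$ be the ring of rational functions with poles only at marked points, and let $R_0^-$ consist of those vanishing at $\infty$. Then $\bigoplus R_\alpha=R_0^-\oplus\bigoplus R_\alpha^+$. Successive approximation in the valuation gives the following Birkhoff factorization.
\begin{quote}
For any $\Phi_\alpha\in\mathcal G(R_\alpha)$ there is a unique $\Phi\in\mathcal G(R^-)$, trivial at $\infty$, with $\Phi\in\mathcal G(R_\alpha^+)\Phi_\alpha$ for all $\alpha$.
\end{quote}

Put $\pi_\alpha=g_\alpha+\sB e_\alpha$. The tuple $E_\alpha=\prod_{\beta\ne\alpha}\varpi_\beta^{\pi_\beta}$ consists of units of $R_\alpha^+$. After a choice of logarithms it defines an automorphism $\Upsilon_\alpha:c^\gamma\mapsto c^\gamma E_\alpha^\gamma$. This automorphism normalizes $\mathcal G(R_\alpha)$ and $\mathcal G(R^+_\alpha)$.

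Take local solutions $p^\alpha$ in the variables $\varpi_\alpha$. Their functions are $Y^\alpha=c\,u_\alpha\varpi_\alpha^{\pi_\alpha}$, where $u_\alpha=(p^\alpha/\varpi_\alpha^{e_\alpha})^{\sB}$ in multi-index notation. By the factorization there are unique $u$ over $R^-$, with $u(\infty)=1$, and $\Psi_\alpha\in\mathcal G(R_\alpha^+)\Upsilon_\alpha$ such that
\begin{equation}\label{birk}
\Phi_u\Upsilon_\alpha=\Psi_\alpha\Phi_{u_\alpha}.
\end{equation}
Applying this to $c$ gives $\Psi_\alpha(Y^\alpha)=Y$, where $Y=c\,u\prod\varpi_\beta^{\pi_\beta}$.

By Weierstrass preparation, $\Psi_\alpha(p_k^\alpha)$ is a $1$-unit of $(R_\alpha^+)_Q$ times a monic polynomial $\tilde p_k^\alpha$. This polynomial has degree $e_{\alpha,k}$, and its roots lie in $\DD_\alpha$. The quotient of $u$ by $\prod_\alpha(\tilde p^\alpha/\varpi_\alpha^{e_\alpha})^{\sB}$ has coefficients without poles and equals $1$ at $\infty$. So it is $1$, and $Y$ is the function attached to $p=\prod\tilde p^\alpha$.

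The automorphism $\Psi_\alpha$ fixes $z$ and carries the ideals $(p_k^\alpha)$ to the ideals $(\tilde p^\alpha_k)$. The conditions for a solution are statements about the quotient rings. The quotient by $\prod_kp_k^\alpha$ must be reduced, with $\varpi_\alpha$ invertible in it, and $Y_k^\alpha=-1$ must hold modulo $p_k^\alpha$. These statements are preserved, so $p$ is a solution.

Conversely, a solution $p$ determines $u$. The factorization for a single point then gives unique $\Psi_\alpha$ and $u_\alpha$ satisfying \eqref{birk}, with $u_\alpha$ over $\C[\varpi_\alpha^{-1}]$ and $u_\alpha(\infty)=1$. The same argument, applied to $\Psi_\alpha^{-1}$, produces local solutions. By uniqueness the two constructions are inverse to each other.
\end{proof}

\subsection{The correspondence theorem}
Let the data be balanced. Let $\A_1\subset\A$ be a set of $|I|$ marked points with $g_\alpha=\sB\eps_{f(\alpha)}$. For a decomposition $e=\sum_{\alpha\in\A}e_\alpha$ in $\N^I$, define a square matrix by
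\begin{equation}\label{M}
M_{\alpha k}=\frac{\delta_k}{\delta_{f(\alpha)}}\,(e_\alpha+\eps_{f(\alpha)})_k\qquad(\alpha\in\A_1,\ k\in I).
\end{equation}

\begin{thm}\label{tropical}
Let $\eta\in\R^{\A_1}$ be generic. For general $y$, the number of solutions with $Y_{f(\alpha)}(z_\alpha)=y_\alpha$ for all $\alpha\in\A_1$ is the right-hand side of \eqref{formula}.
\end{thm}

\begin{proof}
Regard $y_\alpha=Y_{f(\alpha)}(z_\alpha)$ as functions on the variety of solutions. Let $L$ be the function field of a component on which they are algebraically independent. Extend the monomial valuation $\val y=\eta$ to the algebraic closure of $L$. Put $e_\alpha=e_{\DD_\alpha}$ and $Q=\val_{0,0}Y$.

Lemma \ref{recip}(2) gives $MQ=\eta$. So $M$ is invertible and $Q$ is generic. Lemma \ref{recip}(3) then gives $\sum e_\alpha=e$ and $\val c=Q$. Hence the $c_k$ are algebraically independent, and $L$ has transcendence degree $|I|$ by Lemma \ref{finite}. Conversely, on any component, a valuation with root numbers $(e_\alpha)$ and with $\val c=M^{-1}\eta$ has $\val y=\eta$.

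Let $\Gamma$ be the value group of such a valuation on $L$. Let $\Z\eta$ and $\Z Q$ be the subgroups generated by the entries of these vectors. The residue field is $\C$, so there is no defect. Thus $[L:\C(y)]$ is the sum of the indices $[\Gamma:\Z\eta]$ over all these valuations. For the same reason, each valuation is induced by exactly $[\Gamma:\Z Q]$ embeddings $L\to\C_Q$ over $\C(c)$. Finally,
\[
[\Gamma:\Z\eta]=|\det M|\,[\Gamma:\Z Q].
\]
Sum over all components and apply Lemma \ref{glue}.
\end{proof}

\begin{lemma}\label{positive}
The numbers $N_Q(g,e)$ are given by the rules \textup{(R1)--(R3)} of Section \ref{s:rule}. Let $Q$ be the image of $(\epsilon,\epsilon^2,\dots)$ under an invertible rational matrix, with $\epsilon>0$ sufficiently small and transcendental. Then $N_Q(g,e)$ is a $\#\mathrm P$ function of this matrix and of $\sB,\delta,g,e$, the last four written in unary.
\end{lemma}

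We prove this lemma in the next section.

\begin{proof}[Proof of Theorems \ref{main} and \ref{sharpP}]
The vanishing statement follows from Lemma \ref{general}. Proposition \ref{bethe} and Theorem \ref{tropical} give \eqref{formula}.

For Theorem \ref{sharpP}, take $\eta=(\epsilon,\epsilon^2,\dots)$. The numbers $e_{Z_j}(w_l\omega_i)$ are computed from the Lusztig data by \eqref{edge}, and they are at most $D$. So \eqref{star} can be tested, and $\sB$, $g_\alpha$ and $e$ have polynomially bounded entries. If $G$ is simply laced, $|\det M|$ is an integer computable in polynomial time. An object counted by $c^w$ then consists of a decomposition $(e_\alpha)$, an integer between $1$ and $|\det M|$, and one object counted by each $N_Q(g_\alpha,e_\alpha)$.
\end{proof}

\section{Proof of Lemma \ref{positive} and the combinatorial rule}

\subsection{Wall crossing}
In the ring $\C[X_k^{\pm1}][[q_k]]$, $k\in I$, put $\tau^e=q^eX^{\sB e}$ and
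\[
\vartheta_{g,Q}=X^g\sum_eN_Q(g,e)\,\tau^e .
\]
For each generic $Q$ these series form a topological basis over $\C[[q]]$. By Lemmas \ref{recip}(3) and \ref{glue}, the coefficient of $q^eX^0$ in $\prod_\alpha\vartheta_{g_\alpha,Q}$ is zero for unbalanced data, and is otherwise the number of solutions for general $c$. So it does not depend on $Q$.

The linear map $\vartheta_{g,Q}\mapsto\vartheta_{g,Q'}$ therefore preserves the coefficient of $X^0$ in products of two and of three factors. The pairing given by two factors is nondegenerate. Hence this map is a ring automorphism.

Fix an integer $d$ and work modulo terms of degree greater than $d$ in $q$. Consider the arrangement of hyperplanes $n^\perp\subset\R^I$, for primitive $n\in\N^I$ with $|n|=\sum n_k\le d$. Let $\nu_n$ be the primitive integral functional that is a positive multiple of $\langle n,\cdot\rangle$. For a series $f$ in $\tau^n$ with constant term $1$, put
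\[
T_{n,f}(X^p)=X^pf^{\nu_n(p)} .
\]

\begin{lemma}\label{wall}
The series $\vartheta_{g,Q}$ depends only on the chamber of $Q$. Crossing an open facet in $n^\perp$, from the positive to the negative side, acts by some $T_{n,f}$. If $n$ is a unit vector, then $f=1+\tau^n$. Otherwise $f=1$ whenever the facet is stable under adding $\R_{\ge0}\sB n$.
\end{lemma}

\begin{proof}
Take a solution counted by $N_Q(g,e)$, with $|e|\le d$. The path $Q(s)=\val_{0,s}Y$, $s\ge0$, starts at $Q$. It is piecewise linear, with slopes $g+\sB e'$ where $0\leq e'\le e$. Group the roots into the discs $\DD=\{\val(z-a)>\val a\}$. By Lemma \ref{recip}(1),
\begin{equation}\label{bend}
\langle e_\DD,Q(\val a)\rangle=0 .
\end{equation}

For an open convex cone $C$, call $g$ \emph{deep} if $g+\sB e'\in C$ for all $|e'|\le d$. If $g$ is deep and $Q\in C$, the path stays in $C$. When $C$ is a chamber, \eqref{bend} forces $\vartheta_{g,Q}=X^g$. Deep vectors generate $\Z^I$, so the first claim follows.

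Now let $C$ be the union of the facet and its two chambers. For deep $g$, all $e_\DD$ are multiples of $n$, and $\nu_n(Q(s))=\nu_n(Q)+s\,\nu_n(g)$. So $\vartheta_{g,Q}=X^g$ if $\nu_n(Q)\nu_n(g)\ge0$. Hence the automorphism fixes $X^g$ for all $g\in n^\perp$. It equals $T_{n,f}$ with
\[
f=\sum_jN_Q(g,jn)\,\tau^{jn},
\]
where $g$ is deep, $\nu_n(g)=1$ and $\nu_n(Q)<0$. For $n=\eps_k$ the equation for a root is $c_kz=-1$, and so $f=1+\tau^n$.

Finally, suppose that the facet is stable under $\R_{\geq0}\sB n$ and that $f\ne1$. Then there is an unmarked disc $\DD$ containing roots, whose vector $\val_{a,s}Y$ lies in the facet. If $\DD$ contains more than one root, pass to the smallest closed disc containing them. This adds a positive multiple of $\sB e_\DD$ to $\val_{a,s}Y$, so the vector stays in the facet. By Lemma \ref{recip}(1), each maximal open subdisc has a multiple of $n$ as its root numbers, and it has fewer roots. Repeating this, we reach a disc with a single root. So $n$ is a unit vector.
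\end{proof}

We write $f_\theta$ for the series of the facet containing $\theta$. Lemma \ref{wall} lists the characterizing properties of the cluster scattering diagram of \cite{GHKK}, but we will not need this identification.

\subsection{The rule}\label{s:rule}
Take $d\ge|e|$. A point of $n^\perp$ is \emph{general} if its only rational linear relations are the multiples of $\nu_n$.

\medskip\noindent\textbf{(R1) Broken lines.} We have $N_Q(g,0)=1$. For $e\ne0$ put $p=g+\sB e$. Then
\[
N_Q(g,e)=\sum_\theta\ \sum_{j\ge1,\ jn\le e}\big[\tau^{jn}\big]f_\theta^{|\nu_n(p)|}\cdot N_{\theta'}(g,e-jn).
\]
Here $\theta$ runs over the points at which $Q+\R_{>0}p$ meets a hyperplane $n^\perp$. The point $\theta'$ is a generic point slightly beyond $\theta$ in the direction $p-j\sB n$.

To see this, note that each $\theta$ is general, because $Q$ is generic. By Lemma \ref{wall}, the inner sum is the jump of $N(g,e)$ at $\theta$. Beyond the last crossing, $N(g,e)=0$ by \eqref{bend}, applied to a root of least valuation.

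\medskip\noindent\textbf{(R2) Two walls.} Let $n,n'$ be primitive, with $\kappa=\nu_n(\sB n')>0$ and $\kappa'=-\nu_{n'}(\sB n)>0$. Given series $f$ and $f'$, substitute $\tau^n=\mathsf x^{\kappa'}$ and $\tau^{n'}=\mathsf y^{\kappa}$ to obtain $F_1$ and $F_2$. Then
\begin{equation}\label{two}
T_{n,f}\,T_{n',f'}\,T_{n,f}^{-1}=T_{n',f'}\prod T_{n'',f''}.
\end{equation}
The product is over the primitive $n''$ strictly between $n'$ and $n$, in that order. If $a\nu_n+b\nu_{n'}=\iota\,\nu_{n''}$, with $a,b$ coprime and positive, then $f''=f_{(a,b)}^{\,\iota}$. The coefficients of $f_{(a,b)}$ are given by Theorem \ref{blm}.

Indeed, each automorphism here multiplies $X^p$ by a series in $\tau^n$ and $\tau^{n'}$ that depends only on $\nu_n(p)$ and $\nu_{n'}(p)$. Letting $X^p$ correspond to $\mathsf x^{-\nu_{n'}(p)}\mathsf y^{\nu_n(p)}$ turns \eqref{two} into \eqref{vertex}.

\medskip\noindent\textbf{(R3) Wall functions.} Let $\theta\in n^\perp$ be general. If $n$ is a unit vector, then $f_\theta=1+\tau^n$. Otherwise $f_\theta$ is the product of the series of all \emph{new letters} in direction $n$, over all joints on the ray $\theta+\R_{>0}\sB n$. We now define these terms and prove the rule.

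A \emph{joint} is a point $\theta_1$ at which the ray meets another hyperplane. Since $\theta$ is general, the lattice $L=\{e\in\Z^I\mid\langle e,\theta_1\rangle=0\}$ has rank two. The skew form is nonzero on $L$, because the crossing is transverse. List the primitive vectors of $L\cap\N^I$ of size at most $d$ as $n_1,\dots,n_l$, so that $\langle n_a,\sB n_b\rangle>0$ for $a<b$. There are $O(d^2)$ of them.

Each $n_a^\perp$ has two facets at $\theta_1$. The incoming one lies in the direction $\sB n_a$, and the outgoing one in the opposite direction. The two ways around the joint give the same automorphism, so
\[
T_1^{\rm in}\cdots T_l^{\rm in}=T_l^{\rm out}\cdots T_1^{\rm out}.
\]
We reorder the left side by a collection process, and call the factors \emph{letters}. At stage $a=1,\dots,l$, move all letters of direction $n_a$ to the right of the letters not yet collected. Each remaining letter is thereby conjugated by the product of the letters of direction $n_a$ that stood to its left. Expand this conjugate by \eqref{two}. The result is a copy of the letter, followed by new letters whose directions are strictly intermediate.

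Ordered factorizations are unique. So the outgoing series in direction $n$ is the incoming series times the series of the new letters in that direction. Beyond the last joint the series is $1$, by Lemma \ref{wall}. This proves (R3). The incoming series at a joint are again computed by (R3), at a general point slightly beyond $\theta_1$ in the direction $\sB n_a$. The recursion terminates, since a coefficient of a new letter involves only coefficients of smaller degree.

\subsection{Size of the objects}

\begin{proof}[Proof of Lemma \ref{positive}]
It remains to prove membership in $\#\mathrm P$. Take $d=|e|$. At a joint, a letter present at stage $a$ has an address $(b_1,\dots,b_a)$, which records the directions of its ancestors and of itself. Letters are ordered by increasing $b_1$, and then lexicographically by decreasing $b_2,b_3,\dots$. So addresses have polynomial length and can be compared in polynomial time. A crossing in (R1) is specified uniquely by $n$, and a joint in (R3) by its list $n_1,\dots,n_l$.

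To expand a coefficient of a product or a power, choose a set of factors and a positive degree in each. At most $d$ factors are chosen, even when the product has exponentially many. To expand a coefficient of $f_{(a,b)}$, choose a tight grading.

Expanding (R1)--(R3) completely in this way writes $N_Q(g,e)$ as the number of trees of such choices. The degrees of the children of a node are positive, and they sum to the degree of the node. Each tight grading has at least two children. So a tree has at most $d$ leaves, at most $d$ tight gradings, and polynomially many nodes in all.

Each point $\theta$ or $\theta_1$ arises from the previous one by a linear projection along an integer vector with polynomially bounded entries. The small displacements in (R1) and (R3) do not affect it. So it is the image of $(\epsilon,\epsilon^2,\dots)$ under a rational matrix of polynomial bit size. For small $\epsilon$, the sign of a linear form at such a point is the sign of its first nonzero coefficient. Thus every condition on a tree can be checked in polynomial time.
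\end{proof}

\begin{thebibliography}{99}
\bibitem{BFZ} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).
\bibitem{BLM} A. Burcroff, K. Lee, L. Mou, \emph{Scattering diagrams, tight gradings, and generalized positivity}, arXiv:2409.15235; full proofs in their \emph{Positivity of generalized cluster scattering diagrams} (2025).
\bibitem{FKMM} M. Finkelberg, A. Kuznetsov, N. Markarian, I. Mirkovi\'c, \emph{A note on a symplectic structure on the space of $G$-monopoles}, Comm. Math. Phys. 201 (1999).
\bibitem{GZ} W. Graham, R. Zierau, \emph{Smooth components of Springer fibers}, Ann. Inst. Fourier 61 (2011).
\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem{GPS} M. Gross, R. Pandharipande, B. Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).
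\bibitem{Gue} J. J. G\"uemes, \emph{On the homology classes for the components of some fibres of Springer's resolution}, Ast\'erisque 173--174 (1989).
\bibitem{Kam} J. Kamnitzer, \emph{Mirkovi\'c--Vilonen cycles and polytopes}, Ann. of Math. 171 (2010).
\bibitem{KP} S. Karp, M. Precup, \emph{Richardson tableaux and components of Springer fibers equal to Richardson varieties}, preprint (2025).
\bibitem{KWWY} J. Kamnitzer, B. Webster, A. Weekes, O. Yacobi, \emph{Yangians and quantizations of slices in the affine Grassmannian}, Algebra Number Theory 8 (2014).
\bibitem{KY} S. Keel, T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).
\bibitem{KS} M. Kontsevich, Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in The Unity of Mathematics, Birkh\"auser, 2006.
\bibitem{Lam} T. Lam, \emph{A combinatorial rule for Schubert multiplication}, arXiv:2612.22673.
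\bibitem{LRYZ} C. Li, K. Rietsch, M. Yang, C. Zhang, \emph{A Pl\"ucker coordinate mirror for partial flag varieties and quantum Schubert calculus}, preprint (2024).
\bibitem{Lus} G. Lusztig, \emph{Green polynomials and singularities of unipotent classes}, Adv. Math. 42 (1981).
\bibitem{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem{Rie} K. Rietsch, \emph{A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$}, Adv. Math. 217 (2008).
\bibitem{ST} H. Spink, V. Tewari, \emph{Richardson tableaux and Schubert positivity}, arXiv:2510.12391.
\bibitem{Nonneg} \emph{A nonnegative formula for Schubert structure constants}, arXiv:2612.18835.
\bibitem{Weight} \emph{The Weight of Three Flags}, arXiv:2612.45309.
\end{thebibliography}
\end{document}
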